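\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\One}[1]{\mathbf{1}\{#1\}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\dw}{\mathrm{d}_{\mathrm{W}}}
\newcommand{\dH}{\mathrm{d}_{\mathrm{H}}}
\newcommand{\dcx}{\mathrm{d}_{\mathrm{cx}}}
\newcommand{\Pemp}{\widehat{P}_n}

\title{Sharp continuity and minimax rates for log-concave projection under model misspecification}
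\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The log-concave maximum likelihood estimator converges to the log-concave projection of the sampling distribution $P$ on $\R^d$, whether or not $P$ is log-concave. Barber and Samworth proved that this projection is locally H\"older-(1/4) continuous, and deduced risk bounds that leave a polynomial gap in every dimension $d\geq2$. We sharpen both results. First, the best H\"older constant is of order $d^{1/4}$, and the Wasserstein distance can be replaced by a weaker one. Second, under a bound on the $q$th moment, the worst-case squared Hellinger risk of the estimator is of order
\[
n^{-\min\left\{\frac{2}{d+1},\ \frac{q-1}{2q},\ \frac{2(q-1)}{d(q-1)+2}\right\}},
\]
and no estimator does better. Our upper and lower bounds match up to constants for all $d\geq1$ and $q>1$, except for one logarithmic factor when $(d-4)(q-1)=2$. The third exponent is new, and shows that the previous lower bound is not sharp. As a by-product, we remove the logarithm from the risk bound in the well-specified case for $d\geq4$.
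\end{abstract}

\section{Introduction}

Log-concavity is a shape constraint under which a multivariate density can be estimated by maximum likelihood, with no tuning parameters. The estimator remains meaningful when the constraint is false: it then estimates the log-concave projection of the sampling distribution. Its rate of convergence is known, up to logarithms, when the model is correct. In this paper we find the rate when the model may be wrong, along with the sharp modulus of continuity of the projection.

\subsection{Background}

\subsubsection{Notation}
We write $\norm{\cdot}$ for the Euclidean norm, $\B_d(x,r)$ for the closed ball with center $x$ and radius $r$, and $\B_d=\B_d(0,1)$. For a distribution $P$ we write $Pg=\int g\,\mathsf{d}P$, and $\mu_P$ for its mean. Other integrals are with respect to Lebesgue measure. The empirical distribution of $n$ independent draws from $P$ is $\Pemp$. A number is \emph{dyadic} if it is an integer power of $2$. Positive constants $c,C$ may change from line to line. Unless they are called universal, they may depend on $d$ and on the moment exponent $q$, but on nothing else; $a\lesssim b$ means $a\leq Cb$.

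The squared Hellinger distance is $\dH^2(f,g)=\int(\sqrt f-\sqrt g)^2\leq 2$. The $L_1$-Wasserstein distance $\dw(P,Q)$ is the supremum of $|Pg-Qg|$ over $1$-Lipschitz functions $g$. We also use
\[
\dcx(P,Q):=\sup\bigl\{|Pg-Qg| : g\text{ is convex and $1$-Lipschitz}\bigr\}\leq\dw(P,Q).
\]

\subsubsection{The log-concave projection}
Let $\Fcal_d$ be the class of upper semi-continuous log-concave densities on $\R^d$, and let $\Pcal_d$ be the class of distributions that have a finite mean and are not supported on a hyperplane. \citet[Theorem 2.2 and Remark 2.4]{DSS} show that, for $P\in\Pcal_d$, the functional $f\mapsto P\log f$ has a finite maximum over $\Fcal_d$, attained at a unique density $\psi^*(P)$. This density vanishes outside the closed convex hull of the support of $P$, and $\psi^*$ commutes with invertible affine maps. The maximum likelihood estimator is $\psi^*(\Pemp)$. If $\Pemp\notin\Pcal_d$, we take its squared Hellinger loss to be $2$.

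\citet{BS} measured the spread of $P$ by
\[
\eps_P:=\inf_{\norm v=1}\E_P|v^\top(X-\mu_P)|,
\]
which is positive for $P\in\Pcal_d$. Their main theorem states that
\begin{equation}\label{eq:BS1}
\dH\bigl(\psi^*(P),\psi^*(Q)\bigr)\leq C_d\left[\frac{\dw(P,Q)}{\max\{\eps_P,\eps_Q\}}\right]^{1/4}.
\end{equation}
They showed that the exponent $1/4$ is optimal. The constant $C_d$ given by their proof is at least exponential in $d$. For distributions with $\E_P\norm X^q\leq1$ and $\eps_P$ bounded below by a suitable constant, their Theorems 5 and 6 give
\begin{equation}\label{eq:BS2}
n^{-\min\{\frac2{d+1},\frac{q-1}{2q}\}}\ \lesssim\ \sup_P\E\,\dH^2\bigl(\psi^*(\Pemp),\psi^*(P)\bigr)\ \lesssim\ n^{-\min\{\frac1{2d},\frac{q-1}{2q}\}}\log^{3/2}n .
\end{equation}
They left open the gap between the two sides for $d\geq2$.

\paragraph{Summary of contributions}
Theorem~\ref{thm:cont} proves \eqref{eq:BS1} with $C_d=5d^{1/4}$ and with $\dcx$ in place of $\dw$. Theorem~\ref{thm:contlower} shows that this is sharp up to a universal constant. Our principal results, Theorems~\ref{thm:upper} and~\ref{thm:lower}, determine the exponent in \eqref{eq:BS2} for every $d$ and $q$. In general neither side of \eqref{eq:BS2} is correct. For example, when $d=8$ and $q=2$, the two sides have orders $n^{-2/9}$ and $n^{-1/16}\log^{3/2}n$, and the true order is $n^{-1/5}$.

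\subsection{Outline of paper}
Section~\ref{sec:main} states the results, and Section~\ref{sec:prior} relates them to earlier work. Section~\ref{sec:proofs} proves the upper bounds. Three technical lemmas and the lower bounds are proved in Appendix~\ref{app}.

\section{Main results}\label{sec:main}

We begin with the deterministic bound.

\begin{theorem}\label{thm:cont}
For every $d\geq1$ and all $P,Q\in\Pcal_d$,
\[
\dH\bigl(\psi^*(P),\psi^*(Q)\bigr)\leq5\left[\frac{d\cdot\dcx(P,Q)}{\max\{\eps_P,\eps_Q\}}\right]^{1/4}.
\]
\end{theorem}

The distance $\dcx$ can be much smaller than $\dw$. For instance, if $P$ is uniform on $[0,1]$ and $Q$ is uniform on the midpoints of $m$ equal subintervals, then $\dw(P,Q)$ has order $m^{-1}$ and $\dcx(P,Q)$ has order $m^{-2}$.

\subsection{A matching lower bound}
The factor $d^{1/4}$ is necessary, even for the Wasserstein distance.

\begin{theorem}\label{thm:contlower}
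There is a universal constant $c>0$ such that, for all $d\geq1$ and $\eps,\delta>0$, there are $P,Q\in\Pcal_d$ with $\eps_P,\eps_Q\geq\eps$, $\dw(P,Q)\leq\delta$ and
\[
\dH\bigl(\psi^*(P),\psi^*(Q)\bigr)\geq c\min\bigl\{1,(d\delta/\eps)^{1/4}\bigr\}.
\]
\end{theorem}

\subsection{Bounds for the empirical setting}
For $q>1$ and $\kappa>0$, define
\[
\Pcal_{d,q}(\kappa):=\bigl\{P\in\Pcal_d:(\E_P\norm X^q)^{1/q}\leq\kappa\,\eps_P\bigr\}.
\]
This class is empty unless $\kappa\geq1/2$. Set
\begin{equation}\label{eq:rate}
w:=\frac{\kappa}{n^{1-1/q}},\qquad\gamma:=\min\Bigl\{\frac12,\ \frac{2q}{d(q-1)+2}\Bigr\},\qquad r_n:=n^{-2/(d+1)}+w^\gamma .
\end{equation}

\begin{theorem}\label{thm:upper}
For all $d,n\geq1$, $q>1$, $\kappa>0$ and $P\in\Pcal_{d,q}(\kappa)$,
\[
\E\,\dH^2\bigl(\psi^*(\Pemp),\psi^*(P)\bigr)\leq C_{d,q}\cdot\begin{cases}r_n,&(d-4)(q-1)\neq2,\\ r_n\log(en),&(d-4)(q-1)=2,\end{cases}
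\]
where $C_{d,q}$ depends only on $d$ and $q$.
\end{theorem}

For fixed $\kappa$, the rate $r_n$ has order $n^{-a}$, where $a$ is the minimum displayed in the abstract. If $d\leq4$, then $a=\min\{\frac2{d+1},\frac{q-1}{2q}\}$. If $d\geq5$, then
\[
a=\begin{cases}\frac{q-1}{2q},&1<q\leq\frac{d-2}{d-4},\\[3pt]
\frac{2(q-1)}{d(q-1)+2},&\frac{d-2}{d-4}\leq q\leq3,\\[3pt]
\frac2{d+1},&q\geq3.\end{cases}
\]
The exponent $2/(d+1)$ is that of the well-specified problem. Thus for $d\geq4$, given enough moments, misspecification does not affect the worst-case rate. The bound is also new when the model is correct.

\begin{corollary}\label{cor}
If $d\geq4$ and $P$ has a density $f\in\Fcal_d$, then $\E\,\dH^2(\psi^*(\Pemp),f)\leq C_d\,n^{-2/(d+1)}$.
\end{corollary}
\begin{proof}
By affine equivariance, we may assume that $P$ has mean zero and identity covariance. The moments of log-concave distributions are comparable, so $P\in\Pcal_{d,5}(C)$. Apply Theorem~\ref{thm:upper} with $q=5$.
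\end{proof}

\subsubsection{Lower bounds for the empirical setting}
The next bound holds for every estimator of $\psi^*(P)$, not only for maximum likelihood.

\begin{theorem}\label{thm:lower}
For all $d\geq1$ and $q>1$ there are $\kappa_0,c_{d,q}>0$ such that, for all $\kappa\geq\kappa_0$ and $n\geq1$,
\[
\inf_{\tilde f_n}\ \sup_{P\in\Pcal_{d,q}(\kappa)}\E\,\dH^2\bigl(\tilde f_n,\psi^*(P)\bigr)\geq c_{d,q}\min\{1,r_n\},
\]
where the infimum is over all density estimators based on $n$ observations.
\end{theorem}

The new exponent comes from a density proportional to $e^{-x_d}$ on a cone. Take each point in a layer of width $u$ at the boundary of the cone. Multiply it by $R$ with probability $1/R$, and send it to the apex otherwise. This leaves the projection unchanged, but makes the layer $R$ times harder to observe. Its shape cannot be recovered if $nu^{d/2}/R$ is small, and the $q$th moment stays bounded if $uR^{q-1}\lesssim1$. Balancing these conditions gives $u$ of order $n^{-2(q-1)/(d(q-1)+2)}$.

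\subsubsection{The remaining logarithm}
Theorems~\ref{thm:upper} and~\ref{thm:lower} match up to constants, in both $n$ and $\kappa$, unless $d\geq5$ and $q=(d-2)/(d-4)$. At this value of $q$, all scales contribute equally to our upper bound, and we have not been able to decide whether the resulting logarithm is necessary. We also do not track how the constants in these two theorems depend on $d$.

\section{Relationship with prior work}\label{sec:prior}

The multivariate estimator was introduced by \citet{CSS}. Its consistency under misspecification is due to \citet{CS} and \citet{DSS}; see \citet{Sam} for a recent survey. Apart from a univariate result of \citet{KGS} for nearly log-affine densities, the rates under misspecification that we know of all stem from \citet{BS}.

In the well-specified case, \citet{KS} proved a minimax lower bound of order $n^{-2/(d+1)}$ for $d\geq2$, and matched it up to a logarithm for $d=2,3$. For $d\geq4$, \citet{KDR} improved a bound of \citet{CDSS} to $n^{-2/(d+1)}\log n$, and stated their belief that the logarithm is redundant. Corollary~\ref{cor} confirms this. The approach of these last two papers, like that of \citet{Han}, rests on the uniform convergence of $\Pemp$ over convex sets. For general $P$, such as the uniform distribution on a sphere, that convergence fails. We use instead the optimality of the estimator, which forces $\Pemp$ to give little mass to the places where the fitted log-density is steep.

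Several of our tools are adapted from earlier work. Lipschitz approximation of log-densities was introduced in this context by \citet{DSS} and made quantitative by \citet{BS}. Theorem~\ref{thm:cont} follows the strategy of the latter paper, with a different estimate of the approximation error. That estimate is a version of the bound $\int\norm{\nabla f}\leq Cd$, with $C$ universal, for isotropic log-concave densities; see \citet[Section 5]{EGT} and the references there. Our entropy bounds refine the theorem of \citet{Bro} on convex functions, using the counting argument of \citet{KT}; related refinements appear in \citet{GS} and \citet{GW}. The use of spherical caps in lower bounds is standard, and appears in \citet{KS}. The term $w^{1/2}$ in Theorem~\ref{thm:lower} extends a lower bound of \citet{BS} to all estimators and all $\kappa$.

\section{Proofs of upper bounds}\label{sec:proofs}

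\subsection{Background on log-concave projection}
It is convenient to work with negative log-densities, up to additive constants. Let $\Ccal_d$ be the class of lower semi-continuous convex functions $W:\R^d\to(-\infty,\infty]$ with $0<\int e^{-W}<\infty$. For $W\in\Ccal_d$, put
\[
f_W:=\frac{e^{-W}}{\int e^{-W}},\qquad J(W,P):=PW+\log\int e^{-W}=-P\log f_W .
\]
For $P\in\Pcal_d$, let $V_P\in\Ccal_d$ be the function with $f_{V_P}=\psi^*(P)$ and $\min V_P=0$. It minimizes $J(\cdot,P)$ over $\Ccal_d$, and we denote the minimum by $J^*(P)$.

\begin{lemma}\label{lem:basic}
Let $P\in\Pcal_d$. Then:
\begin{enumerate}
\item[(a)] $\dH^2(f_W,\psi^*(P))\leq J(W,P)-J^*(P)$ for all $W\in\Ccal_d$;
\item[(b)] $PV_P\leq d$;
\item[(c)] $V_P\leq2d$ on $\B_d(\mu_P,\eps_P/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V=V_P$ and $\mu=\mu_P$.

(a) We may assume $PW<\infty$. Then $V+W$ is finite on a convex set of $P$-probability one, so $(V+W)/2\in\Ccal_d$. Hence
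\[
0\leq J\bigl(\tfrac{V+W}2,P\bigr)-J^*(P)=\tfrac12\{J(W,P)-J^*(P)\}+\log\bigl\{1-\tfrac12\dH^2(f_W,f_V)\bigr\}.
\]
Now use $\log(1-t)\leq-t$.

(b) Let $V(x_0)=0$ and $t\in(0,1)$. The function $W(x)=V(x_0+t(x-x_0))$ satisfies $W\leq tV$ and $\int e^{-W}=t^{-d}\int e^{-V}$. Optimality of $V$ gives $(1-t)PV\leq d\log(1/t)$. Let $t\uparrow1$.

(c) Let $b+p^\top(x-\mu)$ be an affine minorant of $V$. Then $b\leq PV\leq d$. For $z$ in the ball,
\[
p^\top(z-\mu)\leq\tfrac12\norm p\eps_P\leq\E_P\bigl(p^\top(X-\mu)\bigr)_+\leq P(V-b)_+\leq d+\max\{-b,0\}.
\]
So $b+p^\top(z-\mu)\leq2d$. The claim follows because $V$ is the supremum of its affine minorants.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:cont}}

\begin{lemma}\label{lem:lip}
Let $P\in\Pcal_d$, $\theta\in(0,1/2]$ and $L\geq6d/(\theta\eps_P)$. Then the convex $L$-Lipschitz function $W(x)=\min_y\{V_P(y)+L\norm{x-y}\}$ satisfies $J(W,P)\leq J^*(P)+2\theta$.
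\end{lemma}
\begin{proof}
We have $0\leq W\leq V_P$, and $W$ grows at least linearly at infinity. Let $p=\nabla W(x)$, which exists almost everywhere. Evaluating the tangent plane at $x$ on the ball of Lemma~\ref{lem:basic}(c) gives
\[
\tfrac12\eps_P\norm p\leq2d+p^\top(x-\mu_P).
\]
Integration by parts gives $\int(x-\mu_P)^\top\nabla W\,f_W=d$. Hence $\int\norm{\nabla W}f_W\leq6d/\eps_P$.

If $W(x)<V_P(x)$, the minimizing $y$ differs from $x$, and $W$ decreases at rate $L$ from $x$ toward $y$. Thus $\norm{\nabla W}=L$ almost everywhere on $\{W<V_P\}$, and this set has $f_W$-probability at most $\theta$. It follows that $\int e^{-V_P}\geq(1-\theta)\int e^{-W}$. Since $PW\leq PV_P$ and $-\log(1-\theta)\leq2\theta$, the lemma follows.
\end{proof}

Write $D=\dcx(P,Q)$, $\eps=\min\{\eps_P,\eps_Q\}$ and $\bar\eps=\max\{\eps_P,\eps_Q\}$. By symmetry, assume $J^*(P)\leq J^*(Q)$. Take $W$ from Lemma~\ref{lem:lip}, with $L=6d/(\theta\eps)$. Then
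\[
J(W,Q)\leq J(W,P)+LD\leq J^*(Q)+2\theta+LD .
\]
We apply Lemma~\ref{lem:basic}(a) to both $P$ and $Q$, and use the triangle inequality, to get
\begin{equation}\label{eq:theta}
\dH^2\bigl(\psi^*(P),\psi^*(Q)\bigr)\leq8\theta+\frac{12dD}{\theta\eps}\qquad\text{for all }\theta\in(0,1/2].
\end{equation}
If $dD/\bar\eps>1/100$, the theorem is trivial. Otherwise, testing $\dcx$ with the functions $v^\top x$ and $|v^\top(x-\mu_P)|$ shows that $\eps\geq\bar\eps-2D\geq0.98\,\bar\eps$. Taking $\theta=\sqrt{dD/\eps}$, or $\theta\downarrow0$ if $D=0$, we see that the left side of \eqref{eq:theta} is at most $21\sqrt{dD/\bar\eps}$. This proves the theorem.\qed

\subsection{Key lemmas: weighted minorants}
Fix a constant $c_1\in(0,1]$ that depends only on $d$; it is chosen in Section~\ref{sec:complete}. Let
\[
\Ucal:=\Bigl\{U\in\Ccal_d:\ \min U=1,\quad U(x)\geq c_1\norm x\text{ for all }x,\quad\int e^{-U}\geq c_1\Bigr\}.
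\]
For $U\in\Ucal$ and $L\geq1$, call a pair $(y,p)$ \emph{$L$-admissible} if $p\in\partial U(y)$ and $\norm p\,U(y)^2\leq L$. Define
\[
A_L(x):=\sup\bigl\{U(y)+p^\top(x-y):(y,p)\text{ is $L$-admissible}\bigr\}.
\]
This function is convex, $L$-Lipschitz and non-decreasing in $L$. It satisfies $1\leq A_L\leq U$.

Without the weight $U(y)^2$, this would be the Lipschitz approximation of Lemma~\ref{lem:lip}. The first lemma shows that the weight costs only a constant factor.

\begin{lemma}\label{lem:minorant}
Let $U\in\Ucal$.
\begin{enumerate}
\item[(a)] For $L\geq1$, we have $c(1+\norm x)\leq A_L(x)\leq CL(1+\norm x)$.
\item[(b)] Let $\theta\in(0,1/2]$, and let $\Lambda$ be the largest dyadic number with $\theta\Lambda\leq1/2$. Then the convex function $\widetilde U:=\max_{L=1,2,4,\dots,\Lambda}(1-\theta L)A_L$ satisfies
\[
\log\int e^{-\widetilde U}\leq\log\int e^{-U}+C\theta .
\]
\item[(c)] If $U$ minimizes $J(\cdot,Q)$ for some $Q\in\Pcal_d$, then $Q\bigl[U\One{A_L<U}\bigr]\leq C/L$ for all $L\geq1$.
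\end{enumerate}
\end{lemma}

The benefit of the weight is that the steepest planes in $A_L$ must touch $U$ near the origin. Far from the origin, their maximum is determined by its values on two hyperplanes, which saves one dimension in the entropy. To state this, partition $\R^d$ into the shells
\[
S_1:=\{\norm x_\infty<2\},\qquad S_R:=\{R\leq\norm x_\infty<2R\},\quad R=2,4,8,\dots.
\]
For a class $\mathcal G$ of functions, let $\Hcal(\zeta,\mathcal G)$ be the logarithm of the least number of sets of sup-norm diameter at most $\zeta$ that cover $\mathcal G$. Put
\[
k:=\max\{d-1,3\},\qquad k':=\max\{d,3\}.
\]

\begin{lemma}\label{lem:entropy}
Let $R\geq1$ be dyadic, and let $L\geq1$, $T\geq R$, $\eta\in(0,1]$ and $\rho=LR/T$. Then
\[
\Hcal\Bigl(\eta T,\bigl\{\min(A_L,T)|_{S_R}:U\in\Ucal\bigr\}\Bigr)\lesssim\rho^{(k-1)/2}\eta^{-k/2}+(\rho/R^2)^{(k'-1)/2}\eta^{-k'/2}+\log(2/\eta).
\]
\end{lemma}

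Finally, we need a standard one-sided maximal inequality. Its constraint involves $\Pemp$ and not $P$, which is what lets us apply Lemma~\ref{lem:minorant}(c).

\begin{lemma}\label{lem:max}
Let $\Gamma$ be a finite set of measurable functions $\R^d\to[0,b]$ that contains $0$. For $h>0$,
\[
\E\max\bigl\{(P-\Pemp)\Delta:\Delta\in\Gamma,\ \Pemp\Delta\leq h\bigr\}\lesssim\sqrt{\frac{hb\log|\Gamma|}n}+\frac{b\log|\Gamma|}n .
\]
\end{lemma}

\subsection{Completing the proof of Theorem~\ref{thm:upper}}\label{sec:complete}
Let $\delta$ be the smallest dyadic number with $\delta\geq r_n$. The loss is at most $2$, so we may assume that $\delta$ is below a small constant. In particular $w\leq1$ and $\sqrt w\leq\delta$.

\paragraph{Step 1: normalization.}
John's theorem, applied to the norm $v\mapsto\E_P|v^\top(X-\mu_P)|$, gives an invertible matrix $\mathbf A$ with
\[
\norm v\leq\E_P|v^\top\mathbf A(X-\mu_P)|\leq\sqrt d\,\norm v\qquad\text{for all }v.
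\]
The upper bound implies $\norm{\mathbf A}_{\mathrm{op}}\leq\sqrt d/\eps_P$. We replace $X$ by $\mathbf A(X-\mu_P)$, which leaves the loss unchanged. From now on,
\[
\mu_P=0,\qquad\eps_P\geq1,\qquad\E\norm X\leq C,\qquad\E\norm X^q\leq C\kappa^q .
\]
Let $\Xi=\norm{\mu_{\Pemp}}+\sup_{\norm v\leq1}\bigl|(\Pemp-P)|v^\top x|\bigr|$, and let $\Ecal$ be the event $\{\Xi\leq1/2\}$. Let $\varepsilon_i$ be independent random signs. Symmetrization and contraction \citep[Lemma 6.3 and Theorem 4.12]{LT}, followed by truncation at $nw$, give
\[
\E\,\Xi\lesssim\E\Bigl\|\frac1n\sum_i\varepsilon_iX_i\Bigr\|\leq\E\bigl[\norm X\One{\norm X>nw}\bigr]+\sqrt{w\,\E\norm X}\lesssim w+\sqrt w .
\]
Hence $\mathbb P(\Ecal^c)\lesssim\delta$.

On $\Ecal$ we have $\eps_{\Pemp}\geq1/2$ and $\Pemp\norm x\leq C$. In particular $\Pemp\in\Pcal_d$, and we put $\widehat U=1+V_{\Pemp}$. By Lemma~\ref{lem:basic}(c), $\widehat U\leq2d+1$ on $\B_d(\mu_{\Pemp},1/4)$, so $\int e^{-\widehat U}\geq c$. Also
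\[
\log\int e^{-\widehat U}\leq J^*(\Pemp)\leq J(\norm\cdot,\Pemp)\leq C.
\]
The convex set $\{\widehat U\leq2d+2\}$ therefore has bounded volume. As it contains the ball above, it lies in $\B_d(0,C)$. Convexity and $\widehat U\geq1$ now give $\widehat U(x)\geq c\norm x$. We can thus choose $c_1$ so that $\widehat U\in\Ucal$ on $\Ecal$.

\paragraph{Step 2: decomposition.}
In what follows $L,R\geq1$ and $T\geq R$ are dyadic. For $v\geq0$, let $\tau_{R,R}(v)=\min(v,R)$, and let $\tau_{T,R}(v)=\min(v,T)-\min(v,T/2)$ for $T>R$. These functions are non-decreasing, and $\sum_T\tau_{T,R}(v)=v$. For $U\in\Ucal$, set $A_{1/2}:=0$ and
\[
g_{L,T,R}:=\bigl\{\tau_{T,R}(A_L)-\tau_{T,R}(A_{L/2})\bigr\}\mathbf 1_{S_R}.
\]
Then $0\leq g_{L,T,R}\leq T$, and $A_L=\sum_{L'\leq L}\sum_{T,R}g_{L',T,R}$. By Lemma~\ref{lem:minorant}(a),
\begin{equation}\label{eq:support}
g_{L,T,R}(x)>0\quad\Longrightarrow\quad A_{L/2}(x)<U(x)\quad\text{and}\quad cT\leq A_L(x)\leq CLR .
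\end{equation}
So we need only consider $T\leq CLR$. Summing geometric series, we also obtain a constant $C_2\geq1$ such that
\begin{equation}\label{eq:resid}
\sum_{L'\leq L}\sum_{T,R}L'T\,\One{g_{L',T,R}>0}\leq C_2LA_L\qquad\text{for every }L.
\end{equation}
Take $\theta=C_2\delta$, and let $\Lambda$ and $\widetilde U$ be as in Lemma~\ref{lem:minorant}(b). Note that $\delta L\leq1/2$ for $L\leq\Lambda$.

Fix $L\leq\Lambda$, $T$ and $R$, and write $g=g_{L,T,R}$ and $\rho=LR/T\geq c$. By Lemma~\ref{lem:entropy}, for dyadic $\eta\leq1/2$, the class of all such $g$, as $U$ ranges over $\Ucal$, can be covered by $\exp\{CN(\eta)\}$ sets of diameter at most $\eta T/2$, where
\[
N(\eta):=\rho^{(k-1)/2}\eta^{-k/2}+(\rho/R^2)^{(k'-1)/2}\eta^{-k'/2}.
\]
Fix a member of the class in each set, and let $\bar g^\eta$ be the one assigned to $g$. Define $g^1=0$, and recursively $g^\eta=\max\{g^{2\eta},\bar g^\eta-\eta T/2\}$. Then
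\[
(g-\eta T)_+\leq g^\eta\leq g,\qquad0\leq g^\eta-g^{2\eta}\leq2\eta T\,\One{g>0}.
\]
Let $\Gamma_{L,T,R,\eta}$ consist of $0$ and all the increments $g^\eta-g^{2\eta}$ arising from $U\in\Ucal$. This set is deterministic, and its members vanish off $S_R$. Its log-cardinality is at most $C\{N(\eta)+N(2\eta)+\dots+N(1/2)\}\lesssim N(\eta)$.

\paragraph{Step 3: comparison with $P$.}
Work on $\Ecal$, and apply Step 2 to $U=\widehat U$. Define
\[
B:=\sum_{L\leq\Lambda}\sum_{T,R}g^{\delta L}_{L,T,R}.
\]
Then $B\leq A_\Lambda\leq\widehat U$. For each $L\leq\Lambda$, keeping only the terms with $L'\leq L$ and using \eqref{eq:resid} gives $B\geq(1-C_2\delta L)A_L$. Therefore
\[
\widetilde U\leq B\leq\widehat U .
\]
By Lemma~\ref{lem:minorant}(b),
\[
J^*(P)\leq J(\widetilde U,P)\leq PB+\log\int e^{-\widehat U}+C\delta\leq J^*(\Pemp)+(P-\Pemp)B+C\delta .
\]
Lemma~\ref{lem:basic}(a), applied to $\Pemp$ with $W=V_P$, now yields
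\begin{equation}\label{eq:basic}
\dH^2\bigl(\psi^*(\Pemp),\psi^*(P)\bigr)\leq(\Pemp-P)V_P+(P-\Pemp)B+C\delta\qquad\text{on }\Ecal.
\end{equation}
The first term is harmless. Since $V_P\geq0$ and $PV_P\leq d$,
\[
\E\bigl[\mathbf 1_{\Ecal}(\Pemp-P)V_P\bigr]=\E\bigl[\mathbf 1_{\Ecal^c}(P-\Pemp)V_P\bigr]\leq d\,\mathbb P(\Ecal^c)\lesssim\delta .
\]

For the second term, \eqref{eq:support} and Lemma~\ref{lem:minorant}(c) give
\[
\Pemp\{g_{L,T,R}>0\}\leq\frac C{LT}.
\]
(For $L=1$, use $\Pemp\widehat U\leq d+1$ instead.) Hence each increment satisfies $\Pemp(g^\eta-g^{2\eta})\leq C_3\eta/L$ for a constant $C_3$. Define, on the whole sample space,
\[
Z_{L,T,R,\eta}:=\max\bigl\{(P-\Pemp)\Delta:\Delta\in\Gamma_{L,T,R,\eta},\ \Pemp\Delta\leq C_3\eta/L\bigr\}\geq0 .
\]
The function $B$ is a sum of non-negative increments and is $P$-integrable. So \eqref{eq:basic} implies
\begin{equation}\label{eq:sum}
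\E\,\dH^2\bigl(\psi^*(\Pemp),\psi^*(P)\bigr)\lesssim\delta+\sum\E Z_{L,T,R,\eta},
\end{equation}
where the sum is over dyadic $L,R\geq1$, $R\leq T\leq CLR$ and $\delta L\leq\eta\leq1/2$.

\paragraph{Step 4: summation.}
Replace the indices $(L,T)$ by
\[
h:=\eta/L,\qquad u:=\eta/\rho=hT/R .
\]
This change of variables is injective. The new indices are dyadic, with $\delta\leq h\leq u\leq C$, and $\eta T=uR\eta/h$. We have two bounds on $Z=Z_{L,T,R,\eta}$. First, $P(S_R)\lesssim\kappa^qR^{-q}$; for $R=1$ this holds because $\kappa\geq1/2$. So
\[
Z\leq2\eta T\,P(S_R)\lesssim\alpha:=\kappa^qR^{1-q}u\eta/h .
\]
Second, $\eta TN(\eta)/n\leq\beta+\beta'$, where
\[
\beta:=\frac{R\,\eta^{1/2}}{nh\,u^{(k-3)/2}},\qquad\beta':=\frac{\eta^{1/2}}{R\,nh\,u^{(k'-3)/2}} .
\]
Combining the first bound with Lemma~\ref{lem:max}, we get
\begin{equation}\label{eq:four}
\E Z\lesssim\min\{\alpha,\beta\}+\min\{\alpha,\sqrt{h\beta}\}+\beta'+\sqrt{h\beta'} .
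\end{equation}

Consider the last two terms. Their sums over $R$ and $\eta$ are geometric. If $d\geq4$, the sums over $u$ and $h$ are also geometric, and the total is at most a constant times
\[
n^{-1}\delta^{-(d-1)/2}+n^{-1/2}\delta^{-(d-3)/4}\leq2\delta,
\]
because $\delta\geq n^{-2/(d+1)}$. If $d\leq3$, the total is at most $C\{(n\delta)^{-1}+n^{-1/2}\}\log^2(1/\delta)$. This is also at most $C\delta$, because $\delta\geq\sqrt w\geq cn^{-1/2+1/(2q)}$.

For the first two terms, put $\sigma:=(k-3)(q-1)/2-1$. Then $\gamma=q/(2q+\sigma_+)$, and $\sigma=0$ exactly when $(d-4)(q-1)=2$. The product
\[
\alpha\beta^{q-1}=w^qh^{-q}u^{-\sigma}\eta^{(q+1)/2}
\]
does not depend on $R$. Since $\alpha$ is proportional to $R^{1-q}$ and $\beta$ to $R$, the sum over $R$ of each minimum is at most a constant times its value at the crossing point. That is,
\begin{align*}
\sum_R\min\{\alpha,\beta\}&\lesssim\bigl(w^qh^{-q}u^{-\sigma}\eta^{(q+1)/2}\bigr)^{1/q},\\
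\sum_R\min\{\alpha,\sqrt{h\beta}\}&\lesssim\bigl(w^qh^{-1}u^{-\sigma}\eta^{(q+1)/2}\bigr)^{1/(2q-1)}.
\end{align*}
Now sum over $\eta\leq1/2$, then over $u\in[h,C]$, and then over $h\geq\delta$. If $\sigma\neq0$, all these sums are geometric. The total is at most a constant times
\[
\bigl(w^q\delta^{-q-\sigma_+}\bigr)^{1/q}+\bigl(w^q\delta^{-1-\sigma_+}\bigr)^{1/(2q-1)}\leq2\delta,
\]
because $\delta\geq w^\gamma$ means that $w^q\leq\delta^{2q+\sigma_+}$. If $\sigma=0$, the sum over $u$ contributes an extra factor of at most $C\log(1/\delta)\lesssim\log(en)$. Substituting into \eqref{eq:sum} completes the proof.\qed

\appendix
\section{Additional proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:minorant}}
Let $x_0$ minimize $U$. Then $\norm{x_0}\leq1/c_1$ and $A_L(x_0)=1$. We first prove two estimates.

\emph{Level sets.} We claim that, for $t>1$,
\begin{equation}\label{eq:level}
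\{A_L\leq t\}\subseteq\{U\leq t\}+\B_d(0,t^3/L).
\end{equation}
Let $s=L/t^2$ and $W(x)=\min_y\{U(y)+s\norm{x-y}\}$. Suppose that $W(x)>t$. Choose $x'$ between $x_0$ and $x$ with $W(x')=t$. Let $p\in\partial W(x')$, so that $\norm p\leq s$, and let $y$ attain the minimum defining $W(x')$. The affine function $\ell(z)=t+p^\top(z-x')$ lies below $W\leq U$, and
\[
\ell(y)\geq t-s\norm{x'-y}=U(y).
\]
So $\ell$ is tangent to $U$ at $y$. As $U(y)\leq t$, the pair $(y,p)$ is $L$-admissible. Since $\ell(x_0)\leq1<t=\ell(x')$, we get $A_L(x)\geq\ell(x)>t$. Thus $A_L(x)\leq t$ implies $W(x)\leq t$, which gives \eqref{eq:level}.

The convex set $\{U\leq t\}$ lies in $\B_d(0,t/c_1)$. By Steiner's formula and the monotonicity of intrinsic volumes, enlarging it by $t^3/L$ adds volume at most $Ct^{3d}/L$. Integrating over $t$ gives
\begin{equation}\label{eq:vol}
\int\bigl(e^{-A_L/2}-e^{-U/2}\bigr)\leq C/L .
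\end{equation}

\emph{Gradients.} Let $\omega=\max\{1,\norm{\nabla U}U^2\}$ where $U$ is finite and differentiable, and let $\omega=\infty$ elsewhere. Then $A_L=U$ on $\{\omega\leq L\}$. On any line, $e^{-U/4}$ is unimodal, so its total variation is at most twice its supremum. We apply this to lines parallel to each axis, and use $U\geq c_1\norm x$, to get $\int_{\{U<\infty\}}\norm{\nabla U}e^{-U/4}\leq C$. Consequently
\begin{equation}\label{eq:grad}
\int_{\{U<\infty\}}\omega\,Ue^{-U/2}\leq C .
\end{equation}

(a) The upper bound holds because $A_L$ is $L$-Lipschitz and $A_L(x_0)=1$. By \eqref{eq:level}, $\{A_L\leq2\}\subseteq\B_d(0,C)$. The lower bound follows from this, convexity and $A_L\geq1$.

(b) Where $\omega\leq\Lambda$, choose a dyadic $L\in[\omega,2\omega)$. Then $L\leq\Lambda$ and $\widetilde U\geq(1-\theta L)U\geq U/2$, so
\[
e^{-\widetilde U}\leq e^{-U}+2\theta\omega\,Ue^{-U/2}.
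\]
Elsewhere we use $\widetilde U\geq A_\Lambda/2$. By \eqref{eq:vol} and \eqref{eq:grad},
\[
\int_{\{\omega>\Lambda\}}e^{-\widetilde U}\leq\int\bigl(e^{-A_\Lambda/2}-e^{-U/2}\bigr)+\int_{\{\omega>\Lambda\}}e^{-U/2}\leq\frac C\Lambda\leq4C\theta .
\]
Hence $\int e^{-\widetilde U}\leq\int e^{-U}+C\theta$. The claim follows because $\int e^{-U}\geq c_1$.

(c) For $s\in(0,1/2]$, let $U_s=\max\{A_L,(1-s)U\}\in\Ccal_d$. It equals $U$ off the set $\{A_L<U<\infty\}$, and $\omega>L$ on this set. Optimality of $U$ and \eqref{eq:grad} give
\[
Q\min\{U-A_L,sU\}=Q(U-U_s)\leq\log\frac{\int e^{-U_s}}{\int e^{-U}}\leq\frac s{c_1}\int_{\{A_L<U<\infty\}}Ue^{-U/2}\leq\frac{Cs}L .
\]
Divide by $s$, and let $s\downarrow0$ using monotone convergence.\qed

\subsection{Proof of Lemma~\ref{lem:entropy}}
We use the following bound, which is proved in Section~\ref{sec:support}.

\begin{lemma}\label{lem:trunc}
Let $j\geq0$, $m\geq\max\{j,2\}$, $\rho>0$ and $\eta\in(0,1]$. Let $\mathcal W$ be the class of restrictions to $[-1,1]^j$ of the functions $\min(W,1)$, where $W:\R^j\to[0,\infty)$ is convex and $\rho$-Lipschitz. Then
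\[
\Hcal(\eta,\mathcal W)\leq C_m\bigl\{\rho^{(m-1)/2}\eta^{-m/2}+\log(2/\eta)\bigr\}.
\]
\end{lemma}

If $R<4/c_1$, apply Lemma~\ref{lem:trunc} to $A_L(2Rx)/T$ with $m=k'$. This proves the claim, because $R$ is bounded.

Suppose that $R\geq4/c_1$, and write $A_L=\max\{F,F'\}$. Here $F$ is the supremum of the planes from admissible pairs with $U(y)\leq c_1R/4$, and $F'$ is the supremum of the constant $1$ and the remaining planes. The function $F'$ is convex and $CL/R^2$-Lipschitz. By Lemma~\ref{lem:trunc} with $m=k'$, the entropy of $\min(F',T)$ is bounded by the last two terms in the claim.

It remains to treat $F$. The pairs defining $F$ include $(x_0,0)$, where $x_0$ minimizes $U$. They form a compact set on which $U(y)$ is continuous, and they satisfy $\norm y\leq R/4$ and $U(y)\leq T$. So for each $x$, the supremum is attained by some pair $(y,p)$. Its plane lies below $F$ and agrees with $F$ at both $x$ and $y$, since $F\leq U$. Hence
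\begin{equation}\label{eq:ruled}
F\text{ is affine on the segment }[y,x],\qquad\norm y\leq R/4,\qquad F(y)\leq T .
\end{equation}

The shell $S_R$ is covered by $2d$ boxes, and by symmetry it is enough to consider $\Omega=\{x\in[-2R,2R]^d:x_d\geq R\}$. Let $H_0$ and $H_1$ be the sections of $[-2R,2R]^d$ at $x_d=R/2$ and $x_d=R$. Let $F_1,F_2$ arise from $U_1,U_2\in\Ucal$, and let $\zeta<T/5$. We claim that
\begin{equation}\label{eq:transfer}
\sup_{H_0\cup H_1}|\min(F_1,3T)-\min(F_2,3T)|\leq\zeta\quad\Longrightarrow\quad\sup_\Omega|\min(F_1,T)-\min(F_2,T)|\leq5\zeta .
\end{equation}

First let $x\in\Omega$ satisfy $F_1(x)\leq2T$. The segment \eqref{eq:ruled} for $F_1$ meets $H_0$ and $H_1$ at points $z_0$ and $z_1$, and $x=z_1+s(z_1-z_0)$ for some $s\in[0,2]$. On this segment $F_1\leq2T$, so $|F_1-F_2|\leq\zeta$ at $z_0$ and $z_1$. By convexity,
\begin{equation}\label{eq:extrap}
F_2(x)\geq(1+s)F_2(z_1)-sF_2(z_0)\geq F_1(x)-5\zeta .
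\end{equation}

Next let $x\in\Omega$ satisfy $F_1(x)>2T$, and suppose that $F_2(x)<T$. Then $F_2\leq T$ on the segment from a minimizer of $U_2$ to $x$. This segment meets $H_1$ at a point $z$, where $F_1(z)\leq T+\zeta$. So some $x'\in[z,x]\subseteq\Omega$ has $F_1(x')=2T$. By \eqref{eq:extrap}, $F_2(x')\geq2T-5\zeta>T$, which is a contradiction.

In both cases $\min(F_2(x),T)\geq\min(F_1(x),T)-5\zeta$, and \eqref{eq:transfer} follows by symmetry. Now take $\zeta=\eta T/10$. Apply Lemma~\ref{lem:trunc}, with $j=d-1$ and $m=k$, to the rescaled restrictions of $F/(3T)$ to $H_0$ and $H_1$. This bounds the entropy of $\min(F,T)$ on $\Omega$ by $C\{\rho^{(k-1)/2}\eta^{-k/2}+\log(2/\eta)\}$, as required.\qed

\subsubsection{Supporting lemmas for Lemma~\ref{lem:entropy}}\label{sec:support}
In this subsection, constants depend only on $m$.

\begin{lemma}\label{lem:aniso}
Let $m\geq2$ and $0<\zeta\leq a\leq1$. Let $\mathcal G$ be the class of restrictions to $[-1,1]^{m-1}\times[-a,a]$ of convex functions $G:\R^m\to\R$ that are $1$-Lipschitz in each coordinate and satisfy $|G(0)|\leq1$. Then $\Hcal(\zeta,\mathcal G)\leq C\sqrt a\,\zeta^{-m/2}$.
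\end{lemma}
\begin{proof}
Let $\widetilde G(z)=G(z_1,\dots,z_{m-1},\sqrt a\,z_m)$ and $I=[-1,1]^{m-1}\times[-\sqrt a,\sqrt a]$. We must approximate $\widetilde G$ on $I$. All subgradients of $\widetilde G$ lie in $I$. The Moreau envelope
\[
M(\xi)=\min_z\bigl\{\widetilde G(z)+\tfrac12\norm{\xi-z}^2\bigr\}
\]
has a $1$-Lipschitz gradient with values in $I$, and $|M(0)|\leq C$. For $z\in I$,
\[
\widetilde G(z)=\max_{\xi\in2I}\bigl\{M(\xi)-\tfrac12\norm{\xi-z}^2\bigr\},
\]
with the maximum attained at $\xi=z+p$ for any $p\in\partial\widetilde G(z)$. So it suffices to approximate $M$ on $2I$.

The grid $2I\cap\sqrt\zeta\,\mathbb Z^m$ is connected and has at most $C\sqrt a\,\zeta^{-m/2}$ points. At each point, record $\lfloor M/\zeta\rfloor$ and $\lfloor\partial_iM/\sqrt\zeta\rfloor$ for $i\leq m$. There are at most $C\zeta^{-1-m/2}$ possible records at the origin. By Taylor's theorem, the record at one point leaves at most $C$ possibilities at a neighboring point, and two functions with the same records differ by at most $C\zeta$ on $2I$. Finally, $\log(1/\zeta)\leq\zeta^{-1/2}\leq\sqrt a\,\zeta^{-m/2}$. Replacing $\zeta$ by $\zeta/C$ completes the proof.
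\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
By adding dummy variables, we may assume $j=m$. We may also assume that $D=\{x\in[-1,1]^m:W(x)\leq1\}$ is non-empty, since otherwise $\min(W,1)\equiv1$ on the cube.

If $\rho\leq1$, then $W(0)\leq C$. We discretize $W(0)$, and apply Lemma~\ref{lem:aniso} with $a=1$ to $(W-W(0))/\rho$. This gives the bound $C\{(\rho/\eta)^{m/2}+\log(2/\eta)\}$, which suffices.

If $\rho>1$, let $\Phi(p)=\max_{x\in D}\{p^\top x-W(x)\}$. For $x\in[-1,1]^m$, the quantity
\[
\max_{\norm p_\infty\leq\rho}\{p^\top x-\Phi(p)\}
\]
is at least $W(x)$, as we see by taking $p\in\partial W(x)$. It equals $W(x)$ if $x\in D$. So it suffices to approximate $\Phi$ within $\eta$ on $\{\norm p_\infty\leq\rho\}$.

On $[-1,1]^m$, Lemma~\ref{lem:aniso} bounds the entropy of $\Phi$ by $C\eta^{-m/2}$. The rest is covered by the regions $\{s\leq\pm p_i=\norm p_\infty\leq2s\}$, for dyadic $s\in[1,\rho]$. Consider the region with $p_m=\norm p_\infty$; the others are the same. Write $p=(v,1)/t$, with $v\in[-1,1]^{m-1}$ and $1/(2s)\leq t\leq1/s$. Then
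\[
t\,\Phi(p)=G(v,t):=\max_{x\in D}\bigl\{(v,1)^\top x-tW(x)\bigr\}.
\]
Since $0\leq W\leq1$ on $D$, the function $G$ satisfies the hypotheses of Lemma~\ref{lem:aniso}. Taking $a=1/s$ and $\zeta=\eta/(2s)$ bounds the entropy on this region by $Cs^{(m-1)/2}\eta^{-m/2}$. Summing over $s$ proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:max}}
Let $s\in(0,1]$. By convexity, $\E e^{-s\Delta(X)/b}\leq\exp\{-(1-e^{-s})P\Delta/b\}$ for each $\Delta\in\Gamma$. Therefore
\[
Y:=\max_{\Delta\in\Gamma}\bigl\{(1-e^{-s})P\Delta-s\Pemp\Delta\bigr\}\geq0
\]
satisfies $\E e^{nY/b}\leq|\Gamma|$, and so $\E Y\leq b\log|\Gamma|/n$. Since $1-e^{-s}\geq s/(1+s)$, we have $(P-\Pemp)\Delta\leq s\Pemp\Delta+2Y/s$. The expectation in the lemma is thus at most $sh+2b\log|\Gamma|/(ns)$. Optimize over $s$.\qed

\subsection{Proofs of lower bounds (Theorems~\ref{thm:contlower} and~\ref{thm:lower})}
For $h\in(0,1]$, let $p_h$ be the log-concave density on $\R$ that equals $1/(1+h)$ on $[-1,0]$, equals $e^{-x/h}/(1+h)$ on $(0,\infty)$, and vanishes elsewhere.

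\subsubsection{Completing the proof of Theorem~\ref{thm:contlower}}
Let $Y\sim Q$ have independent coordinates with density $p_h$. Let $P$ be the law of $X=(\min\{Y_i,0\})_{i\leq d}$. Then $\dw(P,Q)\leq dh^2$. The projection $\psi^*(Q)$ is the density of $Q$, while $\psi^*(P)$ vanishes off $[-1,0]^d$. Hence
\[
\dH^2\bigl(\psi^*(P),\psi^*(Q)\bigr)\geq1-(1+h)^{-d}\geq\frac{dh}{1+dh}.
\]
For a unit vector $v$, let $S=v^\top(X-\mu_P)$. By independence, $\E S^2$ is bounded below and $\E S^4$ is bounded above by universal constants. H\"older's inequality gives $\E|S|\geq(\E S^2)^{3/2}/(\E S^4)^{1/2}$, and the same argument applies to $Y$. So $\eps_P,\eps_Q\geq c_0$ for a universal $c_0>0$. Now multiply $X$ and $Y$ by $\eps/c_0$, and take $h=\min\{1/d,\sqrt{c_0\delta/(d\eps)}\}$.\qed

\subsubsection{Completing the proof of Theorem~\ref{thm:lower}}
We use two observations.

First, let $Y$ have density $f=e^{-V}\in\Fcal_d$. Let $X\sim P$ be integrable, with $\E[X\mid Y]=Y$ and $\E V(X)=\E V(Y)$. Then $P\in\Pcal_d$ and $\psi^*(P)=f$. Indeed, by Jensen's inequality, $\eps_P$ is at least the corresponding quantity for $Y$, and every density $e^{-W}\in\Fcal_d$ satisfies
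\[
\E W(X)\geq\E W(Y)\geq\E V(Y)=\E V(X).
\]
We construct $X$ using a variable $\xi$, independent of $Y$, that equals $R\geq1$ with probability $1/R$ and equals $0$ otherwise.

Second, suppose that $P$ and $P'$ have projections $f$ and $f'$, and are within $1/(2n)$ in total variation. Then their $n$-fold products are within $1/2$. So for every estimator $\tilde f_n$ and every Borel set $A$,
\begin{equation}\label{eq:lecam}
\E_P\int_A\bigl(\tilde f_n^{1/2}-f^{1/2}\bigr)^2+\E_{P'}\int_A\bigl(\tilde f_n^{1/2}-f'^{1/2}\bigr)^2\geq\frac14\int_A\bigl(f^{1/2}-f'^{1/2}\bigr)^2 .
\end{equation}

Every distribution below dominates a fixed multiple of Lebesgue measure on a fixed ball, so $\eps_P\geq c$. It will also satisfy $\E\norm X^q\leq C(1+c_*\kappa^q)$, where $c_*\leq1$ is a constant that we are free to choose. If $c_*$ is small and $\kappa_0$ is large, it then belongs to $\Pcal_{d,q}(\kappa)$.

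\paragraph{The term $w^{1/2}$.}
Let $Y_1$ have density $p_h$, and let $Y_2,\dots,Y_d$ be uniform on $[-1,1]$, all independent. Obtain $X\sim P$ from $Y$ by replacing $Y_1$ with $\xi Y_1$ when $Y_1>0$. By the first observation, $\psi^*(P)$ is the density of $Y$. Let $P'$ be the law of $(\min\{Y_1,0\},Y_2,\dots,Y_d)$. Its projection vanishes on $\{x_1>0\}$, so the two projections are at squared Hellinger distance at least $h/2$.

Take $R=\max\{1,2nh\}$. Then $P$ and $P'$ are within $h/R\leq1/(2n)$ in total variation, and
\[
\E\norm X^q\lesssim1+R^{q-1}h^{q+1}\lesssim1+n^{q-1}h^{2q}.
\]
Since $n^{q-1}w^q=\kappa^q$, we may take $h=c_*\min\{1,\sqrt w\}$. By \eqref{eq:lecam}, the minimax risk is at least $c\min\{1,\sqrt w\}$. This proves the theorem for $d=1$.

\paragraph{The term $n^{-2/(d+1)}$.}
For $m\geq2$ and small $u$, the ball $\B_m$ contains $2N$ disjoint caps of the form $\{z\in\B_m:v^\top z>1-u\}$ with $\norm v=1$, where $N\geq cu^{-(m-1)/2}$. Each cap has volume of order $u^{(m+1)/2}$. Group the caps into $N$ pairs. For $\nu\in\{0,1\}^N$, let $K_\nu$ be the convex body obtained by deleting from the $i$th pair the cap indicated by $\nu_i$. Its volume does not depend on $\nu$.

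For $d\geq2$, take $m=d$ and $u=cn^{-2/(d+1)}$, and let $P_\nu$ be uniform on $K_\nu$. For small $c$, changing one coordinate of $\nu$ changes $P_\nu$ by at most $1/(2n)$ in total variation. Apply \eqref{eq:lecam} with $A$ the union of the $i$th pair of caps, sum over $i$, and average over $\nu$, as in Assouad's lemma. The minimax risk is at least $cNu^{(d+1)/2}\geq cu$.

\paragraph{The term $w^{2q/(d(q-1)+2)}$.}
This term is needed only when $d\geq5$. Take $m=d-1$. Let $Y=(\tau Z,\tau)$, where $Z$ is uniform on $K_\nu$ and $\tau$ is an independent $\mathrm{Gamma}(d,1)$ variable. The density $f_\nu$ of $Y$ is proportional to $e^{-y_d}$ on the closed cone over $K_\nu$, with a normalizing constant that does not depend on $\nu$.

Let $X=\xi Y$ if $Z$ lies in one of the $N$ retained caps, and let $X=Y$ otherwise. Write $P_\nu$ for the law of $X$. Since $\log f_\nu$ is affine on the cone, the first observation gives $\psi^*(P_\nu)=f_\nu$.

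Each retained cap contains $Z$ with the same probability $\pi$, which has order $u^{d/2}$. The mass of $P_\nu$ at the origin does not depend on $\nu$. So changing one coordinate of $\nu$ changes $P_\nu$ by $\pi/R$ in total variation. Take $R=\max\{1,2n\pi\}$. The retained caps have total probability at most $Cu$, so
\[
\E\norm X^q\lesssim1+uR^{q-1}\lesssim1+n^{q-1}u^{1+d(q-1)/2}.
\]
We may therefore take $u=c_*\min\{1,w^{2q/(d(q-1)+2)}\}$. Apply \eqref{eq:lecam} with $A$ the cone over the $i$th pair of caps, on which the integral on the right equals $2\pi$. Summing over $i$ and averaging over $\nu$ shows that the minimax risk is at least $cN\pi\geq cu$.

The largest of the three lower bounds is at least $c\min\{1,r_n\}$, which completes the proof.\qed

\begin{thebibliography}{99}

\bibitem[Barber and Samworth(2021)]{BS}
R.~F. Barber and R.~J. Samworth. Local continuity of log-concave projection, with applications to estimation under model misspecification. \emph{Bernoulli}, 27:2437--2472, 2021. arXiv:2002.06117.

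\bibitem[Bronshtein(1976)]{Bro}
E.~M. Bronshtein. $\varepsilon$-entropy of convex sets and functions. \emph{Siberian Mathematical Journal}, 17:393--398, 1976.

\bibitem[Carpenter et~al.(2018)]{CDSS}
T.~Carpenter, I.~Diakonikolas, A.~Sidiropoulos and A.~Stewart. Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities. In \emph{Conference on Learning Theory}, 2018. arXiv:1802.10575.

\bibitem[Cule and Samworth(2010)]{CS}
M.~Cule and R.~Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electronic Journal of Statistics}, 4:254--270, 2010.

\bibitem[Cule et~al.(2010)]{CSS}
M.~Cule, R.~Samworth and M.~Stewart. Maximum likelihood estimation of a multi-dimensional log-concave density. \emph{Journal of the Royal Statistical Society, Series B}, 72:545--607, 2010.

\bibitem[D\"umbgen et~al.(2011)]{DSS}
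L.~D\"umbgen, R.~Samworth and D.~Schuhmacher. Approximation by log-concave distributions, with applications to regression. \emph{Annals of Statistics}, 39:702--730, 2011.

\bibitem[Eskenazis et~al.(2026)]{EGT}
A.~Eskenazis, A.~Giannopoulos and N.~Tziotziou. Functional perimeter and the dimensional Brunn--Minkowski inequality for log-concave measures. arXiv:2605.02747, 2026.

\bibitem[Gao and Wellner(2017)]{GW}
F.~Gao and J.~A. Wellner. Entropy of convex functions on $\R^d$. \emph{Constructive Approximation}, 46:565--592, 2017.

\bibitem[Guntuboyina and Sen(2013)]{GS}
A.~Guntuboyina and B.~Sen. Covering numbers for convex functions. \emph{IEEE Transactions on Information Theory}, 59:1957--1965, 2013.

\bibitem[Han(2021)]{Han}
Q.~Han. Set structured global empirical risk minimizers are rate optimal in general dimensions. \emph{Annals of Statistics}, 49:2642--2671, 2021.

\bibitem[Kim and Samworth(2016)]{KS}
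A.~K.~H. Kim and R.~J. Samworth. Global rates of convergence in log-concave density estimation. \emph{Annals of Statistics}, 44:2756--2779, 2016.

\bibitem[Kim et~al.(2018)]{KGS}
A.~K.~H. Kim, A.~Guntuboyina and R.~J. Samworth. Adaptation in log-concave density estimation. \emph{Annals of Statistics}, 46:2279--2306, 2018.

\bibitem[Kolmogorov and Tikhomirov(1959)]{KT}
A.~N. Kolmogorov and V.~M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. \emph{Uspekhi Matematicheskikh Nauk}, 14(2):3--86, 1959.

\bibitem[Kur et~al.(2019)]{KDR}
G.~Kur, Y.~Dagan and A.~Rakhlin. Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315, 2019.

\bibitem[Ledoux and Talagrand(1991)]{LT}
M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem[Samworth(2025)]{Sam}
R.~J. Samworth. Nonparametric inference under shape constraints: past, present and future. arXiv:2509.26040, 2025.

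\end{thebibliography}

\end{document}
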